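# Left tail of planar Gaussian multiplicative chaos and the Loewner energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find sharp left-tail asymptotics for the Gaussian multiplicative chaos of a planar free field, which is a continuum sum of correlated log-normal variables. For every subcritical parameter and every Jordan domain with analytic boundary, the distribution function of the total mass is equivalent at zero to an explicit constant times a universal function. The field and the domain enter this function only through the value of a quadratic program and the entropy of its minimizer. For the purely logarithmic covariance, the constant is the exponential of the Loewner energy of the boundary, multiplied by the Liouville central charge and divided by 24. We also identify the limit law of the measure conditioned on having small mass. The proofs rest on an asymptotic reparametrization invariance of the Liouville field with large boundary values.

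## 1. Introduction

Gaussian multiplicative chaos, introduced by Kahane [13], is the continuum analogue of a sum of correlated log-normal variables. In the plane it is the area measure of Liouville quantum gravity [6]. For a finite sum $\sum_i e^{Y_i}$, Gulisashvili and Tankov [9] found the sharp asymptotics of the left tail. Their formula has three ingredients:

- the minimum of the covariance form over the simplex, which gives the Gaussian rate in $\log x$;
- the entropy of the minimizer, which shifts $\log x$;
- a constant involving a determinant.

They name multiplicative chaos among the places where log-normal sums arise, and they anticipate further work on models whose tails depend on the whole covariance structure.

Their proof is a Laplace method in fixed dimension, and it does not carry over to a planar chaos. The number of degrees of freedom involved in the rare event grows like $\log(1/x)$, and the nondegeneracy assumption of [9] fails at every interior point of the domain.

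In this paper we show that the three ingredients nevertheless survive. The simplest case of our theorem is the following. Let $\mu$ be the chaos with parameter $\gamma\in(0,2)$ of the field with covariance $\log(R/|z-w|)$. Let $A$ be a Jordan domain with analytic boundary and logarithmic capacity less than $R$, and let $B$ be a disc of the same capacity. Then

$$
\lim_{x\to0}\frac{\mathbb P[\mu(A)\le x]}{\mathbb P[\mu(B)\le x]}
=\exp\Big\{\frac{c_{\rm L}}{24}\,I(\partial A)\Big\},\qquad c_{\rm L}=1+6\Big(\frac2\gamma+\frac\gamma2\Big)^2. \tag{1}
$$

Here $I$ is the Loewner energy, and $c_{\rm L}$ is the central charge of Liouville conformal field theory. The general theorem also covers the free field of any bounded domain containing $\overline A$.

The dependence on the field and on the domain is thus determined up to a factor $1+o(1)$. What remains is one function attached to the unit disc. We do not have a closed form for it, and we determine its logarithm only up to $O(\log(1/x))$.

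### Review of relevant literature

The right tail of a chaos has a universal Pareto profile; see Wong [25]. Less is known about the left tail. Upper bounds of log-normal type go back to Duplantier and Sheffield [6]. Two-sided bounds of that type are due to Nikula [16] for cascades, and to Talarczyk and Wiśniewolski [23] for the logarithmic kernel on a ball. Negative moments for general base measures are treated in [7].

For fields with zero spatial average the tail is much lighter. It has been estimated on the exponential scale by Lacoin, Rhodes and Vargas [14] and by Barashkov, Oikarinen and Wong [2], and in a hierarchical model by Hofstetter and Zeitouni [11]. Exact laws are known for particular integrable fields [1, 19, 20]. To our knowledge, the planar left tail has not been studied with relative error $o(1)$ outside such cases.

The Loewner energy coincides with the universal Liouville action of Takhtajan and Teo [22], by a theorem of Wang [24]. The result closest in form to (1) is due to Johansson and Viklund [12]. They obtain this energy from the partition function of the determinantal Coulomb gas in a Jordan domain. No determinantal structure is available here.

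Several ideas in the proof come from elsewhere. The Liouville field with infinite boundary values was introduced in physics by Zamolodchikov and Zamolodchikov [27], and our construction imitates the Keller–Osserman construction of maximal solutions. Cutting a Liouville partition function along a curve is the basis of [8]. An approximate reparametrization symmetry at the boundary of the hyperbolic disc is familiar in Jackiw–Teitelboim gravity [15].

### Main notation

We fix $\gamma\in(0,2)$ and put $Q=2/\gamma+\gamma/2$. The unit disc is $\mathbb D$, its boundary is $\mathbb T$, and $B_r=r\mathbb D$. The letter $C$ denotes constants that may change from line to line. The zero-boundary free field $h$ on $\mathbb D$ has covariance $G(z,w)=\log|1-z\bar w|-\log|z-w|$.

Let $\Phi$ be a field whose law is locally absolutely continuous with respect to that of a free field. Its chaos is $\mu_\Phi=\lim_{\varepsilon\to0}\varepsilon^{\gamma^2/2}e^{\gamma\Phi_\varepsilon(z)}d^2z$, where $\Phi_\varepsilon$ is the circle average. We use the following standard facts [6, 21].

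- For continuous $\psi$, $\mu_{\Phi+\psi}=e^{\gamma\psi}\mu_\Phi$. Also $\mathbb E\mu_h=(1-|z|^2)^{\gamma^2/2}d^2z$.
- For the Gaussian fields considered here, the mass of an open set has all negative moments.
- If $f$ is conformal, the chaos of $f\cdot\Phi:=\Phi\circ f+Q\log|f'|$ is the pull-back of $\mu_\Phi$.

For a distribution $\varphi$ on $\mathbb T$, we write $\langle\varphi\rangle$ for its average and $\bar\varphi$ for its harmonic extension. We put $D(\varphi)=\frac1{4\pi}\int_{\mathbb D}|\nabla\bar\varphi|^2$, with bilinear form $D(\cdot,\cdot)$. A *circle map* is an orientation-preserving analytic diffeomorphism $u$ of $\mathbb T$. Its derivative in arc length is $u'$, and $u\cdot\varphi=\varphi\circ u+Q\log u'$.

Let $\varphi_*$ be the centered Gaussian field on $\mathbb T$ with covariance $-\log|z-w|$, independent of $h$. Then $X_*=h+\bar\varphi_*$ has covariance $-\log|z-w|$ on the disc. Our universal function is

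$$\Lambda(s)=\log\mathbb E\big[\mu_{X_*}(\mathbb D)^{-s}\big],\qquad s>0 .$$

### Overview of the paper

Section 2 states the results. Section 3 studies the Liouville field in the disc as its boundary values tend to $+\infty$. We show that it has a limit, and that the effect of reparametrizing the boundary on the partition function also has a limit. This second limit is a homomorphism on the group of circle maps, and is therefore trivial. Section 4 proves the main results, first for the disc and then in general, using the reparametrization that makes the minimizer of the quadratic program uniform.

## 2. Left tail of a planar chaos. Results and discussions

Let $A$ be a bounded Jordan domain with analytic boundary, and let $X$ be a centered Gaussian field on $\overline A$ with covariance $K$. We make the following assumption.

**(H)** The function $K(z,w)+\log|z-w|$ is smooth and harmonic in each variable near $\overline A\times\overline A$. Every nonzero smooth signed measure on $\partial A$ has positive $K$-energy. There is a probability measure $\nu$ on $\partial A$, with positive analytic density, whose potential $\int K(\cdot,w)\nu(dw)$ equals a constant $\mathcal E$ on $\partial A$.

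Under (H), $X$ is the sum of a zero-boundary free field in $A$ and the independent harmonic extension of its trace. The potential of $\nu$ equals $\mathcal E$ on all of $\overline A$. Hence $\nu$ solves the continuum version of the quadratic program of [9]:

$$\mathcal E=\min\Big\{\iint K\,d\rho\,d\rho:\ \rho\text{ a probability measure on }\overline A\Big\}.$$

Assumption (H) holds in the two standard cases:

1. $K=\log(R/|z-w|)$ with $R>\operatorname{cap}(A)$. Here $\nu$ is harmonic measure from infinity.
2. $K$ is the Green function of a bounded domain containing $\overline A$. Here $\nu$ is the normalized capacitary measure.

In both cases the density is positive by Hopf's lemma and analytic by reflection.

Let $b:\mathbb T\to\partial A$ be a positively oriented parametrization that maps the uniform law to $\nu$. Let $f:\mathbb D\to A$ be conformal, and put

$$u=b^{-1}\circ f,\qquad \mathcal H=\langle\log|b'|\rangle,\qquad \ell=\log|b'|-\mathcal H,\qquad \sigma^2=\gamma^2\mathcal E .$$

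Thus $\mathcal H$ is the entropy of $\nu$ relative to arc length divided by $2\pi$. Let $\Sigma$ and $\Sigma_*$ be the operators with kernels $K(b(z),b(w))-\mathcal E$ and $-\log|z-w|$ on the zero-average functions in $L^2(\mathbb T,d\theta/2\pi)$. They are injective and differ by a smooth kernel. Define

$$\mathsf C=\det(\Sigma_*^{-1}\Sigma)^{-1/2}\exp\Big\{Q^2\Big(D(\log u')+\langle\log u'\rangle-\tfrac12\langle\ell\,\Sigma^{-1}\ell\rangle\Big)\Big\}. \tag{2}$$

**Theorem 1.** *Suppose that (H) holds. Then, as $s\to\infty$,*

$$\mathbb E\big[\mu_X(A)^{-s}\big]\sim\mathsf C\exp\Big\{\frac{\sigma^2s^2}2-\gamma Q\mathcal Hs+\Lambda(s)\Big\}. \tag{3}$$

*Let $s=s(x)$ solve $\sigma^2s+\Lambda'(s)=\log(1/x)+\gamma Q\mathcal H$. Then, as $x\to0$,*

$$\mathbb P[\mu_X(A)\le x]\sim\frac{\mathsf C}{\sigma s\sqrt{2\pi}}\exp\Big\{\Lambda(s)-s\Lambda'(s)-\frac{\sigma^2s^2}2\Big\}. \tag{4}$$

The next statement describes the growth of $\Lambda$.

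**Proposition 1.** *As $s\to\infty$, we have $\Lambda(s)=(1+\gamma^2/2)\,s\log s+O(s)$, $\Lambda'(s)=O(\log s)$ and $\Lambda''(s)=O(1/s)$.*

**Corollary 1.** *Suppose that (H) holds, and put $L=\log(1/x)$. Then*

$$\log\mathbb P[\mu_X(A)\le x]=-\frac{L^2}{2\sigma^2}+\Big(1+\frac{\gamma^2}2\Big)\frac{L\log L}{\sigma^2}+O(L).$$

We next evaluate $\mathsf C$ for the logarithmic kernel. Let $g$ map $\{|z|>1\}$ conformally onto the exterior of $A$, with $g(\infty)=\infty$ and $g'(\infty)=\operatorname{cap}(A)$. The Loewner energy is [22, 24]

$$I(\partial A)=\frac1\pi\int_{|z|<1}\Big|\frac{f''}{f'}\Big|^2+\frac1\pi\int_{|z|>1}\Big|\frac{g''}{g'}\Big|^2+4\log\frac{|f'(0)|}{g'(\infty)}. \tag{5}$$

It is nonnegative and vanishes only for circles. Define the Grunsky operator $\mathsf B=(\sqrt{kl}\,\beta_{kl})$ by

$$\log\frac{g(z)-g(w)}{g'(\infty)(z-w)}=-\sum_{k,l\ge1}\beta_{kl}z^{-k}w^{-l}.$$

Takhtajan and Teo [22] proved that

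$$I(\partial A)=-12\log\det(1-\mathsf B\mathsf B^*). \tag{6}$$

**Theorem 2.** *Let $K=\log(R/|z-w|)$ with $R>\operatorname{cap}(A)$. Then*

$$\mathcal E=\log\frac R{\operatorname{cap}(A)},\qquad \mathcal H=\log\operatorname{cap}(A),\qquad \mathsf C=\exp\Big\{\frac{1+6Q^2}{24}\,I(\partial A)\Big\}.$$

*In particular, (1) holds.*

**Remark 1.** The positive integer moments of $\mu_X(A)$ are, up to normalization, the integrals of $\prod_{i<j}|z_i-z_j|^{-\gamma^2}$ over $A^n$. The formal choice $\gamma^2=-2$ gives the gas of [12], and also gives $1+6Q^2=-2$. The constant in Theorem 2 then becomes $e^{-I/12}$, which is the limit found in [12]. This is only a consistency check.

Our last result describes the conditional law. The law $\pi_\infty$ is constructed in Proposition 2.

**Corollary 2.** *Suppose that (H) holds. Conditionally on $\mu_X(A)\le x$, the pull-back by $f$ of the measure*

$$\frac{\log(1/x)}{\sigma^2x}\,\mu_X$$

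*converges in law as $x\to0$, in the vague topology on $\mathbb D$, to the chaos of a field with law $\pi_\infty$. The limit depends only on $\gamma$, is Möbius invariant, and has mean $\frac{2Q}{\pi\gamma}(1-|z|^2)^{-2}d^2z$.*

So a compact subset of $A$ with nonempty interior keeps a mass of order $x/\log(1/x)$, and almost all of the mass moves to the boundary.

### Example: the ellipse

Let $A_t$ have semi-axes $1+t$ and $1-t$, where $0\le t<1$, and let $K=\log(R/|z-w|)$ with $R>1$. Then $g(z)=z+t/z$, the capacity is one, and $\mathsf B=\operatorname{diag}(t^k)$. Hence

$$\lim_{x\to0}\frac{\mathbb P[\mu_X(A_t)\le x]}{\mathbb P[\mu_X(\mathbb D)\le x]}=\prod_{k\ge1}(1-t^{2k})^{-(1+6Q^2)/2}.$$

## 3. The Liouville field with large boundary values

### 3.1. Large boundary values. Results and discussions

For a function $\psi$ on $\mathbb D$, put

$$\mathfrak m(\psi)=\int_{\mathbb D}e^{\gamma\psi}(1-|z|^2)^{\gamma^2/2}d^2z,\qquad V(\psi)=-\log\mathbb E\,e^{-\mu_{h+\psi}(\mathbb D)}.$$

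By Jensen's inequality, $0<V(\psi)\le\mathfrak m(\psi)$. We call $\psi$ *admissible* if it is harmonic and $\mathfrak m(\psi)<\infty$. For such $\psi$, let $\mathbb P^\psi$ be the law of $\Phi=h+\psi$ reweighted by $e^{V(\psi)-\mu_\Phi(\mathbb D)}$. For a boundary distribution $\varphi$, the symbols $V(\varphi)$ and $\mathbb P^\varphi$ refer to $\bar\varphi$.

A *state* is a mixture of the laws $\mathbb P^\psi$. Möbius maps send states to states. We write $\pi\preceq\pi'$ if there is a coupling with $\Phi\le\Phi'$ and $\mu_\Phi\le\mu_{\Phi'}$.

We write $\pi_k\to\pi$ if expectations converge for every bounded *measurable* function of $\Phi|_{B_r}$ and every $r<1$. This implies convergence in law of the pair $(\Phi,\mu_\Phi)$. The order $\preceq$ is preserved under mixtures. It is also preserved under convergence in law of the pair, because the couplings are tight and the order is closed.

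**Proposition 2.** *There is a Möbius invariant law $\pi_\infty$ such that $\mathbb P^{L+\psi}\to\pi_\infty$ as $L\to\infty$, for every bounded harmonic $\psi$. It dominates every state, and for some constant $a_0$,*

$$\mathbb E_\infty\Phi=a_\infty(z):=a_0-Q\log(1-|z|^2),\qquad \mathbb E_\infty\mu_\Phi=\frac{2Q}{\pi\gamma}\frac{d^2z}{(1-|z|^2)^2}.$$

*Let $\pi_k$ be states with locally integrable means. Then the functions $w_k=a_\infty-\mathbb E_k\Phi$ are nonnegative and subharmonic, and the following hold.*

*(a) Suppose that, for each $r<1$, the averages of $w_k$ over $\partial B_r$ are bounded in $k$. Then on each $B_r$ the laws $\pi_k$ have uniformly integrable densities with respect to the law of $h$. In particular, they have a convergent subsequence.*

*(b) Suppose that $w_k-c_k\to0$ locally uniformly for a bounded sequence of numbers $c_k$. Suppose also that every smooth linear functional of $\Phi$ has a log-concave law under $\pi_k$. Then $\pi_k\to\pi_\infty$ and $c_k\to0$.*

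We now turn to reparametrizations. For smooth $\varphi$ and a circle map $u$, put

$$S(\varphi)=D(\varphi)+Q\langle\varphi\rangle,\qquad S_u(\varphi)=S(u\cdot\varphi)-S(\varphi).$$

We have $D(\varphi)=-\frac1{4\pi^2}\iint\log|z-w|\,d\varphi(z)\,d\varphi(w)$, so the form $D(\varphi\circ u)-D(\varphi)$ has a smooth kernel. Therefore $S_u$ extends to a polynomial of degree two that is continuous on every Sobolev space of distributions. It does not change when a constant is added to $\varphi$. Define

$$t(u,\varphi)=\exp\{-S_u(\varphi)-V(u\cdot\varphi)+V(\varphi)\}.$$

Choose $r<1$ such that $u$ extends conformally to a neighborhood of the closure of $O=\{r<|z|<1\}$, with $u(O)\subset\mathbb D$. If $\Phi$ is a field on $\mathbb D$, then $u\cdot\Phi$ is a field on $O$.

**Theorem 3.** *There is a function $\mathcal R$ of the trace of a field on $\partial B_r$, almost surely positive and finite, with the following properties.*

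*(a) If $\bar\varphi$ and $\overline{u\cdot\varphi}$ are admissible, then for every function $F\ge0$ of the field in $O$,*

$$t(u,\varphi)\,\mathbb E^{u\cdot\varphi}[F(\Phi)]=\mathbb E^{\varphi}[(\mathcal RF)(u\cdot\Phi)]. \tag{7}$$

*(b) For every smooth $\varphi$, $t(u,L+\varphi)\to1$ as $L\to\infty$. Moreover, if $r<r'<1$ and $F$ is a bounded function of the field in $\{r<|z|<r'\}$, then*

$$\mathbb E_\infty[(\mathcal RF)(u\cdot\Phi)]=\mathbb E_\infty[F(\Phi)]. \tag{8}$$

### 3.2. Large boundary values. Proofs

We begin with some consequences of convexity. Expand a Gaussian field in a Cameron–Martin basis of bounded functions, and condition its chaos on the first $n$ coefficients. This gives a martingale approximation of the total mass, which is a log-convex function of these coefficients and of a deterministic shift. Applying Prékopa's theorem [17] and letting $n\to\infty$, we obtain the following.

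**(P1)** $V$ is convex. For admissible $\psi$, we have $V(\psi)\ge V(\psi(0))$. Indeed, the averages of $\psi$ over rotations of order $k$ converge locally uniformly to $\psi(0)$, and Fatou's lemma applies.

**(P2)** Reweight a Gaussian field by $e^{-M}$ or by $M^{-s}$, where $M$ is its total mass. Then a linear functional $\xi$ with original variance $v$ satisfies

$$\mathbb Ee^{\lambda(\xi-\mathbb E\xi)}\le e^{\lambda^2v/2},$$

and so its variance is at most $v$. Indeed, by the Cameron–Martin formula, $\log\mathbb Ee^{\lambda\xi}-\lambda^2v/2$ is concave in $\lambda$. This is a form of the Brascamp–Lieb inequality [4].

Differentiating the Cameron–Martin formula also gives

$$\mathbb E^\psi\Phi=\psi-\gamma\int G(\cdot,y)\,\mathbb E^\psi\mu_\Phi(dy),\qquad \Delta\,\mathbb E^\psi\Phi=2\pi\gamma\,\mathbb E^\psi\mu_\Phi. \tag{9}$$

**Lemma 1.** *Let $\psi$ be admissible. As $\rho\uparrow1$, the law of $(\Phi,\mu_\Phi)$ and the mean of $\Phi$ under $\mathbb P^{\psi(\rho\,\cdot)}$ converge to those under $\mathbb P^\psi$. If $\psi\le\psi'$ are admissible, then $\mathbb P^\psi\preceq\mathbb P^{\psi'}$.*

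*Proof.* Since $e^{\gamma\psi}$ is subharmonic, $\mathfrak m(\psi(\rho\,\cdot))\le\mathfrak m(\psi)$. By the lemmas of Fatou and Scheffé, $e^{\gamma\psi(\rho\,\cdot)}\to e^{\gamma\psi}$ in $L^1(\mathbb E\mu_h)$. So the total masses converge in $L^1$. The reweighting densities are bounded by $e^{\mathfrak m(\psi)}$, and the first claim follows.

For the second claim we may therefore assume that $\psi$ and $\psi'$ are harmonic near $\overline{\mathbb D}$. Replace the two fields by discrete free fields on $\mathbb D\cap\varepsilon\mathbb Z^2$ with these boundary values. Replace the chaos by

$$\sum_z\varepsilon^2(1-|z|^2)^{\gamma^2/2}e^{\gamma\Phi_z-\gamma^2\operatorname{Var}(\Phi_z)/2}\,\delta_z .$$

The two reweighted laws have the same ferromagnetic interaction, the same single-site potentials, and ordered boundary values. By the Holley–Preston inequality [18], they have an ordered coupling.

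For $\gamma<2$, the discrete chaos converges in law to the continuum chaos [21, Section 5]. The convergence is joint with that of the field, because tilting by a smooth linear functional multiplies the discrete chaos by a uniformly convergent function. The expected mass near $\mathbb T$ is uniformly small, so the bounded weight $e^{-\mu(\mathbb D)}$ converges too. Let $\varepsilon\to0$. ∎

**Lemma 2.** *There is $\kappa>0$ such that $V(L)\ge\kappa e^{L/Q}$ for all large $L$.*

*Proof.* Let $n=\lfloor e^{L/Q}\rfloor$ and $z_j=(1-2/n)e^{2\pi ij/n}$. The discs of radius $1/n$ around the points $z_j$ are disjoint. Let $Y_j$ be the average of $h$ on the boundary of the $j$th disc, and let $\bar Y=\frac1n\sum_jY_j$.

Condition on $h$ outside the discs and rescale each disc to $\mathbb D$. Since $L-Q\log n\ge0$, (P1) gives

$$e^{-V(L)}\le\mathbb E\,e^{-\sum_jV(Y_j)}\le\mathbb E\,e^{-nV(\bar Y)}.$$

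We have $\operatorname{Var}Y_j\le C$. For $j\ne k$, we have $\operatorname{Cov}(Y_j,Y_k)=G(z_j,z_k)\le C\,d(j,k)^{-2}$, where $d$ is the distance modulo $n$. Hence $\operatorname{Var}\bar Y\le C/n$, and

$$e^{-V(L)}\le e^{-n/(2C)}+e^{-nV(-1)}.\qquad∎$$

*Proof of Proposition 2.* For $r\in[\frac12,1)$, let $\psi_r$ be the harmonic extension of $\Phi$ from $\partial B_r$ into $B_r$, evaluated at $rz$, plus $Q\log r$. Under every state, conditionally on the field outside $B_r$, the rescaled field in $B_r$ has law $\mathbb P^{\psi_r}$. For the field $h$, the variance of $\psi_r(z)$ is at most $-\log(r(1-|z|^2))$. So (P2) gives, for any number $q$,

$$\mathbb E^\psi\mathfrak m(\psi_r-q)\le\pi r^{-\gamma^2/2}\qquad\text{whenever }\ \mathbb E^\psi\psi_r\le q. \tag{10}$$

*Step 1: the mean is bounded above.* The function $a_L=\mathbb E^L\Phi$ is radial. By (9), $ra_L'(r)=\gamma\,\mathbb E^L\mu_\Phi(B_r)$. The mean of $\psi_r$ is the constant $q(r)=a_L(r)+Q\log r$. If $q=q(r)>0$, the convexity of $V$ gives

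$$V(\psi_r)-V(\psi_r-q)\le\gamma q\,\mathbb E^{\psi_r}\mu_\Phi(\mathbb D).$$

Take expectations, and use (P1), Jensen's inequality and (10). This gives $V(q)-C\le q\,r\,a_L'(r)$.

By Lemma 2, there is $q_0$, independent of $L$, such that $q'\ge q^2$ whenever $q\ge q_0$. Since $q\le L$ on $[\frac12,1)$, the function $q$ cannot blow up there. Hence $q(r)\le\max\{q_0,(1-r)^{-1}\}$.

By Lemma 1, $a_L$ therefore increases to a locally bounded limit $a_\infty$. The same lemma gives $\mathbb E^\psi\Phi\le a_\infty$ for every admissible $\psi$, because each $\psi(\rho\,\cdot)$ is bounded.

*Step 2: proof of (a).* By Step 1 and (10), $\mathbb E_k\mathfrak m(\psi_r)$ is bounded in $k$. By subharmonicity, $e^{\gamma\psi_r}\le C\,\mathfrak m(\psi_r)$ on compact sets. The means $\mathbb E_k\psi_r(0)$ are bounded below by assumption, so $\psi_r(0)$ is tight.

By Harnack's inequality, outside an event of arbitrarily small probability, $\mathfrak m(\psi_r)$ and the $C^1$ norm of $\psi_r$ on a given compact set are bounded by a constant. In that case $\mathbb P^{\psi_r}$ has a bounded density with respect to the law of $h+\psi_r$. By the Cameron–Martin theorem, the latter law, restricted to a smaller disc, has an $L^2$-bounded density with respect to the law of $h$.

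Free fields in different discs have equivalent laws on common compact subsets, so uniform integrability follows. The Dunford–Pettis theorem and a diagonal argument give a convergent subsequence.

*Step 3: the limit.* The laws $\mathbb P^L$ increase with $L$, and (a) applies to them for $L\ge0$. Any two subsequential limits dominate each other, so $\mathbb P^L$ has a limit $\pi_\infty$. For bounded $\psi$, the law $\mathbb P^{L+\psi}$ lies between $\mathbb P^{L-\|\psi\|_\infty}$ and $\mathbb P^{L+\|\psi\|_\infty}$, so it has the same limit.

A Möbius map $m$ sends $\mathbb P^L$ to $\mathbb P^{L+Q\log|m'|}$, so $\pi_\infty$ is Möbius invariant. By Lemma 1, it dominates every state.

By monotone convergence, $\mathbb E_\infty\Phi=a_\infty$ and $\Delta a_\infty=2\pi\gamma\,\mathbb E_\infty\mu_\Phi$. The invariance $a_\infty\circ m+Q\log|m'|=a_\infty$ gives the two stated formulas. Finally, (9) and domination give

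$$\Delta w_k=2\pi\gamma\,(\mathbb E_\infty\mu_\Phi-\mathbb E_k\mu_\Phi)\ge0. \tag{11}$$

*Step 4: proof of (b).* By (a), we may pass to a subsequence along which $\pi_k\to\pi\preceq\pi_\infty$. The masses of compact sets are uniformly integrable by domination. Smooth linear functionals are uniformly integrable because their laws are tight and log-concave.

Since $\Delta w_k\to0$ in the sense of distributions, (11) shows that $\pi$ and $\pi_\infty$ have the same mean measure. In an ordered coupling, the two chaos measures are thus equal.

Berestycki, Sheffield and Sun [3, Theorem 1.1] proved that a zero-boundary free field plus a possibly random continuous function is almost surely determined by its chaos. Hence $h|_{B_r}$ is a measurable function of $\mu_h|_{B_r}$. By absolute continuity, the same function recovers the field under $\pi$ and under $\pi_\infty$. So $\pi=\pi_\infty$, and the convergence of the means gives $c_k\to0$. ∎

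The following elementary lemma will be used twice.

**Lemma 3.** *Let $P_k$ and $P_k'$ be probability laws with $t_kP_k'=\xi P_k$, for numbers $t_k>0$ and a positive function $\xi$. Suppose that, under $P_k$, $\xi$ converges in law to a finite variable $\xi_\infty$. Then $\liminf t_k\ge\mathbb E\xi_\infty$. If in addition $\xi$ is tight under $P_k'$, then $\xi$ is uniformly integrable under $P_k$, and $t_k\to\mathbb E\xi_\infty<\infty$.*

*Proof.* We have $t_k=\int\xi\,dP_k$, so the first claim is Fatou's lemma. If $\xi$ is tight under $P_k'$, the inequality $t_kP_k'(\xi\le n)\le n$ shows that $t_k$ is bounded. Then $\int_{\xi>n}\xi\,dP_k=t_kP_k'(\xi>n)$ is uniformly small for large $n$. ∎

*Proof of Theorem 3. Part (a).* Consider two Gaussian fields on $O$: the restriction of $h+\overline{u\cdot\varphi}$, and the field $u\cdot(h+\bar\varphi)$. Let $\Gamma_1^\varphi$ and $\Gamma_2^\varphi$ be the laws of their traces $\eta$ on $\partial B_r$.

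Given $\eta$, the two fields have the same law. Each is a zero-boundary free field in $O$ plus the harmonic function with boundary values $\eta$ and $u\cdot\varphi$.

The covariances of the traces are $\Sigma_1=G(z,w)$ and $\Sigma_2=G(u(z),u(w))$. They are injective, elliptic of order $-1$, and differ by a smooth kernel. The means are smooth. By the Feldman–Hájek theorem, all the laws $\Gamma_i^\varphi$ are equivalent. We claim that

$$\varrho:=e^{-S_u(\varphi)}\,\frac{d\Gamma_1^\varphi}{d\Gamma_2^\varphi}\quad\text{does not depend on }\varphi. \tag{12}$$

The mean of $\Gamma_i^\varphi$ is $m_i+\delta_i$, where, on $\partial B_r$,

$$m_1=Q\,\overline{\log u'},\qquad m_2=Q\log|u'|,\qquad \delta_1=\overline{\varphi\circ u},\qquad \delta_2=\bar\varphi\circ u .$$

Assume first that $\varphi$ is smooth. Let $H$ be harmonic in $O$, equal to $\varphi\circ u$ on $\mathbb T$, and zero on $\overline{B_r}$. Let $\omega=\frac1{2\pi}\partial_rH\,|dz|$ on $\partial B_r$, with the derivative taken from $O$.

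The function $\overline{\varphi\circ u}-H$ is the Green potential of $\omega$. Likewise $\bar\varphi-H\circ u^{-1}$, with the second term extended by zero, is the Green potential of $u_*\omega$. Therefore $\Sigma_i\omega=\delta_i$ for *both* values of $i$. By the Cameron–Martin formula,

$$\frac{d\Gamma_i^\varphi}{d\Gamma_i^0}(\eta)=\exp\Big\{\int\Big(\eta-m_i-\frac{\delta_i}2\Big)d\omega\Big\}.$$

The terms in $\eta$ cancel in the ratio. So (12) reduces to

$$-\int(m_1-m_2)\,d\omega-\frac12\int(\delta_1-\delta_2)\,d\omega=S_u(\varphi)-S_u(0). \tag{13}$$

Computing the energies of the two Green potentials, we find

$$\int\delta_1\,d\omega=\frac1{2\pi}\int|\nabla H|^2-2D(\varphi\circ u),\qquad \int\delta_2\,d\omega=\frac1{2\pi}\int|\nabla H|^2-2D(\varphi).$$

Thus the second term on the left of (13) equals $D(\varphi\circ u)-D(\varphi)$.

Next, $v=\overline{\log u'}-\log|u'|$ is harmonic in $O$ and vanishes on $\mathbb T$. Since $u$ preserves the unit circle, $\partial_r\log|u'|=u'-1$ on $\mathbb T$. By Green's formula, the first term on the left of (13) equals

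$$Q\,\langle(\varphi\circ u)\,\partial_rv\rangle=2Q\,D(\varphi\circ u,\log u')-Q\langle\varphi\rangle+Q\langle\varphi\circ u\rangle .$$

The two terms add up to $S_u(\varphi)-S_u(0)$, which proves (13). The identities $\Sigma_i\omega=\delta_i$ and (13) extend to distributions $\varphi$ by continuity. Hence (12) holds in general.

It remains to insert the weights $e^{-\mu(\mathbb D)}$. The masses of $O$ and $u(O)$ correspond to each other by conformal covariance. By the Markov property, the conditional expectations of $e^{-\mu(\mathbb D\setminus O)}$ and $e^{-\mu(\mathbb D\setminus u(O))}$, given the respective fields in the annuli, are functions $U_1(\eta),U_2(\eta)\in(0,1]$. They do not depend on $\varphi$. So (7) holds with $\mathcal R=\varrho\,U_1/U_2$.

*Part (b).* Let $\varphi$ be smooth. By Proposition 2, both $\mathbb P^{L+\varphi}$ and $\mathbb P^{u\cdot(L+\varphi)}$ converge to $\pi_\infty$. The variables $\mathcal R(\Phi)$ and $\mathcal R(u\cdot\Phi)$ depend on the field in compact subsets of $\mathbb D$. So (7) and Lemma 3 give

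$$t(u,L+\varphi)\to\tau(u):=\mathbb E_\infty[\mathcal R(u\cdot\Phi)]\in(0,\infty).$$

They also give (8) with its right side multiplied by $\tau(u)$. The limit $\tau(u)$ does not depend on $\varphi$.

Since $(u\circ v)\cdot\varphi=v\cdot(u\cdot\varphi)$, we have

$$t(u\circ v,L)=t(v,L+Q\log u')\,t(u,L).$$

Hence $\tau(u\circ v)=\tau(u)\tau(v)$. Clearly $\tau=1$ on rotations.

The rotation number of $e^{i\alpha}u$ takes every value as $\alpha$ varies, so we may choose $\alpha$ for which it is Diophantine. An analytic circle diffeomorphism with Diophantine rotation number is analytically conjugate to a rotation, by the theorem of Herman and Yoccoz [10, 26]. Therefore $\tau(u)=\tau(e^{i\alpha}u)=1$. ∎

## 4. Left tail of a planar chaos. Proofs

*Proof of Proposition 1.* Let $M_*=\mu_{X_*}(\mathbb D)$. For the upper bound, we use (P1) and Lemma 2:

$$\gamma^{-1}\Gamma(s)\,e^{\Lambda(s)}=\int_{\mathbb R}e^{\gamma sc}\,\mathbb Ee^{-V(c+\varphi_*)}\,dc\le\int_{\mathbb R}e^{\gamma sc-V(c)}\,dc\le e^{\gamma Qs\log s+Cs}.$$

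Since $\gamma Q-1=1+\gamma^2/2$, this is the required upper bound.

For the lower bound, we use the entropy inequality, as in [2]. Let $n=\lceil s\rceil$ and $\delta=1-|z|$. Write $\varphi_*=\sum_{k\ge1}k^{-1/2}(\alpha_k\cos k\theta+\alpha_k'\sin k\theta)$ with independent standard Gaussian coefficients.

Define a new law $\tilde{\mathbb P}$ by giving $\alpha_k$ and $\alpha_k'$ variance $k/n$ for $k\le n$, and by shifting $h$ by $-Q\log(1+n\delta)$. Its relative entropy is at most $\sum_{k\le n}\log(n/k)+Q^2n/2\le Cn$. Under $\tilde{\mathbb P}$,

$$\operatorname{Var}\bar\varphi_*(z)=\sum_{k\ge1}\frac{|z|^{2k}}{\max(k,n)}\le1+\log\Big(1+\frac1{n\delta}\Big).$$

Consequently,

$$\tilde{\mathbb E}M_*\le C\int_0^1\Big(\delta+\frac1n\Big)^{\gamma^2/2}(1+n\delta)^{-\gamma Q}\,d\delta\le Cn^{-1-\gamma^2/2}.$$

The entropy inequality and Jensen's inequality give $\Lambda(s)\ge-s\log\tilde{\mathbb E}M_*-Cn$, which is the lower bound.

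Finally, Chen [5, Theorem 1] proved that $\lambda^{-1}\log\mathbb Ee^{\lambda F}$ is convex in $\lambda\in\mathbb R$ when $F$ is a convex function of a Gaussian vector with all exponential moments. Apply this to the logarithms of the martingale approximations of $M_*$. Their negative moments converge, by conditional Jensen's inequality. So $\zeta(s)=\Lambda(s)/s$ is concave.

The function $\zeta$ is also nondecreasing, and equals $(1+\gamma^2/2)\log s+O(1)$. Hence $0\le\zeta'(s)\le2(\zeta(s)-\zeta(s/2))/s\le C/s$. It follows that $\Lambda'=\zeta+s\zeta'=O(\log s)$ and $0\le\Lambda''\le2\zeta'\le C/s$. ∎

We now express negative moments through states. Write $X=Z+X_0$, where $Z=\int X\,d\nu$. Since the potential of $\nu$ is constant on $\overline A$, the variable $Z$ has variance $\mathcal E$ and is independent of $X_0$. The field $X_0$ has covariance $K-\mathcal E$. Put $M_0=e^{-\gamma Q\mathcal H}\mu_{X_0}(A)$, so that

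$$\mu_X(A)=e^{\gamma Z+\gamma Q\mathcal H}M_0. \tag{14}$$

Define a probability law on pairs $(c,X_0)$, $c\in\mathbb R$, by

$$d\mathbb Q_s=\mathcal Z(s)^{-1}\exp\{\gamma sc-e^{\gamma c}M_0\}\,dc\,d\mathbb P,\qquad \mathcal Z(s)=\gamma^{-1}\Gamma(s)\,\mathbb E[M_0^{-s}].$$

We write $\mathbb E_s$ for its expectation. Under $\mathbb Q_s$, the law of $X_0$ is reweighted by $M_0^{-s}$, and $e^{\gamma c}M_0$ is an independent Gamma$(s)$ variable. By the approximation used for (P1), linear functionals of $(c,X_0)$ have log-concave laws. Put

$$\Phi=f\cdot(X_0+c-Q\mathcal H),\qquad \chi=X_0\circ b+Q\ell .$$

Then $\mu_\Phi(\mathbb D)=e^{\gamma c}M_0$ and $\langle\chi\rangle=0$, and $\Phi$ has boundary values $u\cdot(c+\chi)$. Given $(c,\chi)$, the law of $\Phi$ under $\mathbb Q_s$ is $\mathbb P^{u\cdot(c+\chi)}$. Thus $\Phi$ is distributed according to a state. Let $w_s=a_\infty-\mathbb E_s\Phi$.

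A star will mark the special case $A=\mathbb D$, $X_0=X_*$, $f=b=\mathrm{id}$, in which $\chi=\varphi_*$.

**Lemma 4.** *Suppose that $\log\mathcal Z(s)\ge\gamma Qs\log s-Cs$ for large $s$. Then the average of $w_s$ over $\partial B_\rho$ is bounded, uniformly in large $s$ and $\rho\le1-1/s$. Moreover, $\chi$ is bounded in probability in $H^{-1}(\mathbb T)$ under $\mathbb Q_s$.*

*Proof.* The function $\log\mathcal Z$ is convex, with derivative $\gamma\,\mathbb E_sc$. Hence $\mathbb E_sc\ge Q\log s-C$.

The measure $\lambda_s=\mathbb E_s\mu_\Phi$ has total mass $s$. Gaussian integration by parts gives

$$\mathbb E_s\Phi(z)=\mathbb E_sc-Q\mathcal H+Q\log|f'(z)|-\gamma\int\big(K(f(z),f(y))-\mathcal E\big)\,\lambda_s(dy).$$

For a smooth function $\phi$ on $\mathbb T$, put $J_\phi(\rho)=\langle\phi\,\mathbb E_s\Phi(\rho\,\cdot)\rangle$. The kernel above is $-\log|z-y|$ plus a smooth function on $\overline{\mathbb D}^2$. The Fourier series of the logarithm shows that $\rho\mapsto\langle\phi\log|\rho\,\cdot-y|\rangle$ is Lipschitz on $[\frac12,1]$, with constant $C\|\phi\|_{H^1}$, uniformly in $y$. Therefore, with $\rho_s=1-1/s$,

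$$|J_\phi(1)-J_\phi(\rho_s)|\le C\|\phi\|_{H^1}. \tag{15}$$

Take $\phi=u'$, which has average one. Then

$$J_{u'}(1)=\mathbb E_sc+Q\langle u'\log u'\rangle\ge Q\log s-C,$$

while $a_\infty\le a_0+Q\log s$ on $\partial B_{\rho_s}$. By (15), $\langle u'\,w_s(\rho_s\,\cdot)\rangle\le C$. Since $w_s\ge0$ and $\min u'>0$, the average of $w_s$ over $\partial B_{\rho_s}$ is bounded. Subharmonicity gives the same bound for smaller radii.

If $\langle\phi\rangle=0$, then $J_\phi(\rho_s)=-\langle\phi\,w_s(\rho_s\,\cdot)\rangle=O(\|\phi\|_\infty)$. By (15), the mean of $u\cdot(c+\chi)$ is bounded in $H^{-1}$ modulo constants. Hence $\mathbb E_s\chi$ is bounded in $H^{-1}$. By (P2), $\mathbb E_s\|\chi-\mathbb E_s\chi\|^2_{H^{-1}}$ is bounded as well. ∎

We first treat the special case.

**Lemma 5.** *Under $\mathbb Q_s^*$, as $s\to\infty$, the law of $\Phi$ converges to $\pi_\infty$, and $\chi\to0$ in probability in $H^{-1}(\mathbb T)$.*

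*Proof.* Lemma 4 applies by Proposition 1. The function $w_s$ is radial and subharmonic. So it is nondecreasing in the radius, and bounded by $C$ on $B_{1-1/s}$.

Let $T\to\infty$ be the hyperbolic radius of $B_{1-1/s}$. Divide the range $[T/2,T]$ of hyperbolic radii into $\lfloor\sqrt T\rfloor$ equal intervals. On one of them, $w_s$ increases by at most $C/\lfloor\sqrt T\rfloor$. Let $z_s$ be a point whose hyperbolic radius is the midpoint of this interval, and let $m_s$ be a Möbius map with $m_s(0)=z_s$.

The law of $m_s\cdot\Phi$ is a state, and its mean is $a_\infty-w_s\circ m_s$. By construction, $w_s\circ m_s-w_s(z_s)\to0$ locally uniformly. Proposition 2(b) gives $w_s(z_s)\to0$. Since $|z_s|\to1$, monotonicity shows that $w_s\to0$ locally uniformly. A second application of Proposition 2(b) proves the first claim.

Let $\xi_n(\rho)$, $n\ne0$, be the $n$th Fourier coefficient of $\Phi$ on $\partial B_\rho$. It is centered under $\mathbb Q_s^*$ and under $\mathbb P^L$, by rotation invariance. By (P2), and by Fatou's lemma for the second inequality,

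$$\mathbb E_s^*|\xi_n(1)-\xi_n(\rho)|^2\le C(1-\rho),\qquad \mathbb E_\infty|\xi_n(\rho)|^2\le C(1-\rho).$$

Letting $s\to\infty$ and then $\rho\to1$, we see that $\xi_n(1)\to0$ in probability. Since $\mathbb E_s^*|\xi_n(1)|^2\le1/(2|n|)$ by (P2), the second claim follows. ∎

*Proof of Theorem 1. Negative moments.* Under $\mathbb P$, the field $\chi$ is Gaussian with smooth mean $Q\ell$ and covariance $\Sigma$. The operator $\Sigma^{-1}-\Sigma_*^{-1}$ is smoothing. So the law of $\chi$ has a density $p$ with respect to that of $\varphi_*$, and $\log p$ is a polynomial of degree two that is continuous on $H^{-1}$. Moreover,

$$p(0)=\det(\Sigma_*^{-1}\Sigma)^{-1/2}\exp\Big\{-\frac{Q^2}2\langle\ell\,\Sigma^{-1}\ell\rangle\Big\}.$$

Put $W=p\,e^{S_u}$. This function is continuous, and bounded on bounded subsets of $H^{-1}$. Since $S_u(0)=Q^2(D(\log u')+\langle\log u'\rangle)$, we have $W(0)=\mathsf C$.

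Let $F\ge0$ be a function of $\chi$ and of the field in $O$. Changing the law of $\chi$ to that of $\varphi_*$ and using (7), we obtain

$$
\begin{aligned}
\mathcal Z(s)\,\mathbb E_s[F(\chi,\Phi)]
&=\int e^{\gamma sc}\,\mathbb E\Big[p(\varphi_*)\,e^{-V(u\cdot(c+\varphi_*))}\,\mathbb E^{u\cdot(c+\varphi_*)}F(\varphi_*,\Phi)\Big]dc\\
&=\mathcal Z^*(s)\,\mathbb E_s^*\big[W(\chi)\,\mathcal R(u\cdot\Phi)\,F(\chi,u\cdot\Phi)\big].
\end{aligned}\tag{16}
$$

This is the setting of Lemma 3, with $t_s=\mathcal Z(s)/\mathcal Z^*(s)$ and $\xi=W\mathcal R$. By Lemma 5 and (8), under $\mathbb Q_s^*$ the variable $W(\chi)\mathcal R(u\cdot\Phi)$ converges in law to a variable with mean $\mathsf C$. Hence $\liminf t_s\ge\mathsf C>0$.

Together with Proposition 1, this verifies the hypothesis of Lemma 4 for $\mathcal Z$. So $W(\chi)$ is tight under $\mathbb Q_s$. By Lemma 4 and Proposition 2(a), so is $\mathcal R(\Phi)$. Lemma 3 now gives $t_s\to\mathsf C$, that is,

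$$\mathbb E[M_0^{-s}]\sim\mathsf C\,e^{\Lambda(s)}. \tag{17}$$

Formula (3) follows from (14).

*The distribution function.* Let $s=s(x)$ and $y=\log M_0+\Lambda'(s)$. For fixed $\lambda\in\mathbb R$, (17) and Proposition 1 give

$$\mathbb E_se^{-\lambda y}=\exp\{\Lambda(s+\lambda)-\Lambda(s)-\lambda\Lambda'(s)+o(1)\}\to1 .$$

Hence $y\to0$ in $\mathbb Q_s$-probability.

Let $N$ be the standard normal distribution function. By (14) and the definition of $s$,

$$\mathbb P[\mu_X(A)\le x\mid X_0]=N(-\sigma s-y/\sigma)=\frac{e^{-\sigma^2s^2/2-sy}}{\sigma s\sqrt{2\pi}}\,k_s(y),$$

where the last equality defines $k_s$. Mills' ratio gives $k_s(y)\to1$ as $s\to\infty$ and $y\to0$. It also gives $k_s(y)\le2$ for $y\ge-\sigma^2s/2$.

For $y<-\sigma^2s/2$, use $N(-v)\le e^{-\max(v,0)^2/2}$. This gives $k_s(y)\le\sigma s\sqrt{2\pi}\,e^{-\sigma^2s^2/8}$. Thus $k_s(y)$ is uniformly bounded, and

$$\mathbb E_s|k_s(y)-1|\to0. \tag{18}$$

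Taking expectations in the conditional probability, we get

$$\mathbb P[\mu_X(A)\le x]=\frac{e^{-\sigma^2s^2/2-s\Lambda'(s)}}{\sigma s\sqrt{2\pi}}\;\mathbb E[M_0^{-s}]\;\mathbb E_s[k_s(y)].$$

Formula (4) follows from (17) and (18). ∎

*Proof of Corollary 1.* Put $L'=L+\gamma Q\mathcal H$. The exponent in (4) equals

$$\Lambda(s)-\frac{L'^2}{2\sigma^2}+\frac{\Lambda'(s)^2}{2\sigma^2},$$

and $s=L/\sigma^2+O(\log L)$. Apply Proposition 1. ∎

*Proof of Theorem 2.* The measure $\nu$ is harmonic measure from infinity, so we may take $b=g|_{\mathbb T}$. The values of $\mathcal E$ and $\mathcal H$ follow. The kernel of $\Sigma$ is

$$-\log|z-w|+\operatorname{Re}\sum_{k,l\ge1}\beta_{kl}z^{-k}w^{-l}.$$

In the real Fourier basis, $\Sigma_*^{-1/2}\Sigma\Sigma_*^{-1/2}-1$ is the block matrix

$$\begin{pmatrix}\operatorname{Re}\mathsf B&\operatorname{Im}\mathsf B\\ \operatorname{Im}\mathsf B&-\operatorname{Re}\mathsf B\end{pmatrix}.$$

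Its eigenvalues are plus and minus the singular values of the symmetric matrix $\mathsf B$. By (6),

$$\det(\Sigma_*^{-1}\Sigma)^{-1/2}=\det(1-\mathsf B\mathsf B^*)^{-1/2}=e^{I(\partial A)/24}.$$

The energy of a charge of total mass zero on $\partial A$ is $1/(2\pi)$ times the Dirichlet integral of its potential over the plane. Splitting the plane along $\partial A$ gives

$$\tfrac12\langle\ell\,\Sigma^{-1}\ell\rangle=D(\ell)+D(\ell\circ u). \tag{19}$$

Put $\ell_f=\log|f'|$ and $\ell_g=\log|g'|=\ell+\mathcal H$ on $\mathbb T$, so that $\log u'=\ell_f-\ell_g\circ u$. Let $k$ be the curvature of $\partial A$. On $\mathbb T$ we have

$$(k\circ f)|f'|=1+\partial_r\log|f'|,\qquad (k\circ g)|g'|=1+\partial_r\log|g'|.$$

Apply Green's formula inside and outside the circle. For every smooth function $Y$ on $\partial A$,

$$2D(Y\circ f,\ell_f)+\langle Y\circ f\rangle=\frac1{2\pi}\int_{\partial A}kY\,|dz|=\langle Y\circ g\rangle-2D(Y\circ g,\ell_g).$$

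For $Y=\ell_g\circ g^{-1}$, this reads

$$2D(\ell_g\circ u,\ell_f)+\langle\ell_g\circ u\rangle=\mathcal H-2D(\ell).$$

Therefore,

$$D(\log u')+\langle\log u'\rangle=D(\ell_f)+D(\ell\circ u)+2D(\ell)+\log|f'(0)|-\mathcal H .$$

Subtracting (19) leaves $D(\ell_f)+D(\ell)+\log(|f'(0)|/g'(\infty))$, which is $I(\partial A)/4$ by (5). So (2) gives $\mathsf C=\exp\{(\frac1{24}+\frac{Q^2}4)I(\partial A)\}$.

A disc of the same capacity has the same $\mathcal E$ and $\mathcal H$, and has $\mathsf C=1$. Thus (4) implies (1). ∎

*Proof of Corollary 2.* Let $F$ be a bounded function of the field in $\{r<|z|<r'\}$, where $r'<1$. By (16), the uniform integrability in Lemma 3, and (8), we have $\mathbb E_sF\to\mathbb E_\infty F$.

The same holds for a bounded function of the field in $B_{r'}$. Indeed, condition on the field outside $B_{r''}$, where $r<r''<r'$. This replaces $F$ by a function of the field in the annulus, and that function is the same for all states and hence valid for $\pi_\infty$. So the law of $\Phi$ under $\mathbb Q_s$ converges to $\pi_\infty$.

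Under $\mathbb Q_s$, the measure $\mu_\Phi$ is the pull-back of $\mu_X/\mu_X(A)$ multiplied by an independent Gamma$(s)$ variable. This variable is asymptotic in probability to $s\sim\log(1/x)/\sigma^2$.

By (18), the law of $X_0$ under $\mathbb Q_s$ and its law given $\mu_X(A)\le x$ differ by $o(1)$ in total variation. Finally, given $X_0$ and the event $\mu_X(A)\le x$, the variable $\sigma^{-1}\log(x/\mu_X(A))$ is the overshoot of a standard Gaussian variable above the level $\sigma s+y/\sigma$. This level tends to infinity in probability, so $\mu_X(A)/x\to1$. The corollary follows. ∎
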